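\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sP}{\mathsf{P}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Genus four fibrations and geography]
{Genus four fibrations and the geography of surfaces of general type with $K^2\le 9\chi-10$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14J29; Secondary 14D06, 14J17}
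\keywords{Surfaces of general type, geography, cyclic quotient singularities}
\setcounter{section}{-1}

\begin{abstract}
We prove that every pair of positive integers $(\chi,K^2)$ with $2\chi-6\le K^2\le 9\chi-10$ is realized by a minimal complex surface of general type. This solves the geography problem outside nine lines parallel to the Bogomolov--Miyaoka--Yau line. The surfaces of high slope are fibred in genus $4$ curves $y^5=x^3+ax+b$.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{Pe81}, Persson studied the \emph{geography problem}: which pairs $(\chi,K^2)$ are the invariants of a minimal surface of general type? Both numbers are positive, and the inequalities of Noether and Bogomolov--Miyaoka--Yau give
\[
2\chi-6\le K^2\le 9\chi .
\]
A pair of positive integers in this range is called \emph{admissible}. Persson realized the admissible pairs with $K^2\le 8\chi$, except on some of the lines $K^2=8\chi-m$ with $m\le 19$.

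The region $K^2>8\chi$ is harder to reach. Sommese \cite{So84} applied base changes to a fibration on a ball quotient of Hirzebruch \cite{Hi83}, and showed that all rational slopes $c_1^2/c_2$ in $[1/5,3]$ occur. Roulleau and Urz\'ua \cite{RU15} proved that the slopes of simply connected surfaces are dense in $[2,3]$. As for prescribed pairs, the strongest published results known to us are due to Z.~Chen \cite{Ch87}, \cite{Ch91}. The second paper reaches $K^2\le 9\chi-347$ for large $\chi$ (this constant is quoted from memory and is not used below). Finally, every point of the line $K^2=9\chi$ is realized by an \'etale cover of the Cartwright--Steger surface \cite{CS10}, which has $p_g=q=1$ and $K^2=9$.

Our result needs no lower bound on $\chi$.

\begin{main}
Every admissible pair with $K^2\le 9\chi-10$ is realized by a minimal surface of general type.
\end{main}

In terms of Chern numbers the condition is $c_1^2\le 3c_2-40$. So an admissible pair that does not occur must lie on one of the lines $K^2=9\chi-k$ with $1\le k\le 9$. We do not settle these nine lines.

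The construction uses the cyclic quintuple covers of $\PP^1$ branched at four points. These curves are the fibres of a fibration on certain ball quotients with $\chi=5$ and $K^2=45$ that are covered by Hirzebruch's surface; see \cite{Is83}, \cite{BC08}, and \cite{BSS26} for the monodromy. The idea of changing the base is Sommese's. We combine it with twists by the automorphism of order $5$, which produce degenerate fibres contributing very little to $9\chi-K^2$.

The sections are arranged as follows.

Section~\ref{sec.prel} collects the known results that we use.

In Section~\ref{sec.main} we attach a genus $4$ fibration to a suitable rational function $j$ on a curve.

In Section~\ref{sec.fibres} we find its singular fibres by resolving cyclic quotient singularities, and we express $\chi$ and $K^2$ in terms of the ramification of $j$ (Proposition~\ref{prop.inv}).

In Section~\ref{sec.exist} we construct the required functions $j$ from trivalent graphs on surfaces (Proposition~\ref{prop.exist}).

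Section~\ref{sec.proof} contains the proof of the Main Theorem. The fibrations cover the range $K^2\ge 8\chi-7$, and bidouble covers fill the strip between this range and Persson's.

\medskip
\noindent\textbf{Notation and conventions.}
The ground field is $\CC$. For a smooth projective surface $S$ we put $\chi=\chi(\oo_S)$ and
\[
k=9\chi-K_S^2=c_2(S)-3\chi .
\]
The fractional part of a real number $c$ is $\{c\}=c-\lfloor c\rfloor$. In a list of integers, exponents indicate repetition.

\section{Preliminaries}\label{sec.prel}

\subsection{Persson's theorem}
We need only the following part of it.

\begin{theorem}[\cite{Pe81}; see also {\cite[Chapter VII]{BHPV}}]\label{thm.persson}
Every admissible pair with $K^2\le 8\chi-20$ is realized by a minimal surface of general type.
\end{theorem}

\subsection{Fibrations and cyclic quotients}\label{sub.cyclic}
Let $f\colon S\to B$ be a genus $4$ fibration over a curve of genus $g$. For $p\in B$ set $\varepsilon(p)=\chi_{\rm top}(f^{-1}(p))+6$. By \cite[Chapter III]{BHPV},
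\begin{equation}\label{eq.fib}
\chi(\oo_S)=\deg f_*\omega_{S/B}+3(g-1),\qquad
c_2(S)=12(g-1)+\sum_p\varepsilon(p).
\end{equation}

Suppose that $\mu_N$ acts on a smooth family of curves over a disc, by multiplication on the coordinate $\tau_1$ of the disc and faithfully on the central fibre. The quotient is fibred by $t=\tau_1^N$, and the image of the central fibre has multiplicity $N$. Consider a point whose stabilizer has order $n>1$. Let a generator multiply a local coordinate of the fibre by $\rho$, and $\tau_1$ by $\rho^q$ with $0<q<n$. We say that the point has \emph{valency} $q/n$.

The image of this point is resolved by the Hirzebruch--Jung string of $n/q$, which we call an \emph{arm}. For the valencies $1/n$, $2/5$ and $3/5$, the multiplicities of the arm in the fibre are respectively
\[
\tfrac Nn(1),\qquad \tfrac N5(2,1),\qquad \tfrac N5(3,1),
\]
starting from the curve that meets the central component.

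\subsection{Bidouble covers}
Let $Y$ be a smooth rational surface. Let $D_1,D_2,D_3$ be nonzero smooth divisors whose sum $D$ is reduced with normal crossings, and suppose that $D-D_i\sim 2L_i$ for each $i$. Then there is a smooth connected $(\ZZ/2)^2$-cover $\pi\colon S\to Y$ with
\begin{equation}\label{eq.bidouble}
2K_S\sim\pi^*(2K_Y+D),\qquad K_S^2=(2K_Y+D)^2,\qquad
\chi(\oo_S)=1+\sum_{i=1}^3\chi(\oo_Y(-L_i));
\end{equation}
see \cite{Pa91}, \cite{Cat99}.

\section{The main construction}\label{sec.main}

For $e\in\{1,2,3,4,6,10\}$ define $s(e)$ by
\[
s(1)=s(4)=s(10)=0,\qquad s(2)=1,\qquad s(3)=s(6)=3 .
\]

\begin{definition}\label{def.good}
A nonconstant rational function $j$ on a smooth connected projective curve $B$ is \emph{good} if:
\begin{itemize}
\item[(i)] the zeros of $j$ have order $3$, and the zeros of $j-1$ have order $1$ or $2$;
\item[(ii)] the order $e$ of each pole belongs to $\{1,2,3,4,6,10\}$;
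\item[(iii)] the sum of $e+s(e)$ over all poles is divisible by $5$.
\end{itemize}
We write $n_e$ for the number of poles of order $e$, $\nu$ for the number of simple zeros of $j-1$, and $r$ for the total ramification of $j$ over $\PP^1\setminus\{0,1,\infty\}$.
\end{definition}

The degree of $j$ is $d=\sum e\,n_e$. By the Hurwitz formula, the genus $g$ of $B$ satisfies
\begin{equation}\label{eq.genus}
12(g-1)=\sum_e(e-6)n_e-3\nu+6r .
\end{equation}

For $\lambda\in\CC(B)^*$ put
\[
a=-3j(j-1)\lambda^2,\qquad b=2j(j-1)^2\lambda^3,\qquad
\Delta=4a^3+27b^2=-108\,j^2(j-1)^3\lambda^6 .
\]
Then $4a^3/\Delta=j$ and $27b^2/\Delta=1-j$. Let $e(p)\ge0$ be the pole order of $j$ at $p$, and define $\theta(p)$ by
\[
30\,\theta(p)=\min(3\ord_pa,\ 2\ord_pb)=\ord_p\Delta-e(p).
\]
In particular,
\begin{equation}\label{eq.theta}
\sum_p\theta(p)=-d/30 .
\end{equation}

\begin{lemma}\label{lem.twist}
If $j$ is good, then $\lambda$ can be chosen so that, modulo $\ZZ$,
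\[
\theta(p)\equiv
\begin{cases}
s(e)/5&\text{at a pole of order $e$},\\
1/2&\text{at a simple zero of $j-1$},\\
0&\text{elsewhere}.
\end{cases}
\]
\end{lemma}

\begin{proof}
These conditions prescribe $\ord_p\lambda$ modulo $5$. It must be $e+s(e)$ at a pole, $2$ at a simple zero of $j-1$, $-1$ at a zero of $j$ or a double zero of $j-1$, and $0$ elsewhere. The divisor $A$ with these coefficients satisfies
\[
6\deg A=6\sum_{\rm poles}(e+s(e))+15\nu-5d\equiv0\pmod 5 .
\]
Since $\operatorname{Pic}^0(B)$ is divisible, $A\sim5A'$ for some divisor $A'$. Take $\lambda$ with divisor $A-5A'$.
\end{proof}

Fix such a $\lambda$. We denote by $f\colon S\to B$ the relatively minimal smooth model of the genus $4$ curve
\begin{equation}\label{eq.curve}
y^5=x^3+ax+b
\end{equation}
over $\CC(B)$. A basis of its regular differentials is
\[
\eta_1=\frac{dx}{y^4},\qquad \eta_2=\frac{dx}{y^3},\qquad
\eta_3=\frac{x\,dx}{y^4},\qquad \eta_4=\frac{dx}{y^2}.
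\]
For $h\in\CC(B)^*$, the \emph{rescaling} $(x,y,a,b)\mapsto(h^5x,h^3y,h^{10}a,h^{15}b)$ does not change $S$. It adds $\ord_ph$ to $\theta(p)$, and multiplies the four differentials by $h^{-7},h^{-4},h^{-2},h^{-1}$.

\section{The singular fibres and the invariants of $S$}\label{sec.fibres}

Fix $p\in B$ and a local coordinate $t$ at $p$. With $\theta=\theta(p)$ and $e=e(p)$, set
\[
(\gamma_1,\gamma_2,\gamma_3,\gamma_4)=
\Bigl(7\theta+\frac{3e}{10},\ 4\theta+\frac e{10},\ 2\theta,\ \theta\Bigr),
\qquad \varphi(p)=\sum_{i=1}^4\{\gamma_i\}.
\]

\begin{proposition}\label{prop.local}
\leavevmode
\begin{itemize}
\item[(i)] After adding a meromorphic multiple of $\eta_1$ to $\eta_3$, the forms $t^{\lfloor\gamma_i\rfloor}\eta_i$ are a local basis of $f_*\omega_{S/B}$ at $p$.
\item[(ii)] If $p$ is neither a pole of $j$ nor a simple zero of $j-1$, then the fibre is smooth and $\varepsilon=\varphi=0$. At the other points the values are
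\[
\begin{array}{c|cccccc|c}
 &e=1&e=2&e=3&e=4&e=6&e=10&\text{simple zero of }j-1\\ \hline
\varepsilon&4&6&13&6&8&1&6\\
\varphi&2/5&3/5&8/5&3/5&4/5&0&1
\end{array}
\]
\end{itemize}
\end{proposition}

\begin{proof}
The values of $\varphi$ follow from its definition and Lemma~\ref{lem.twist}. For the other assertions we may rescale and assume $0\le\theta<1$. If $\theta=e=0$, then $a,b$ are regular and $\Delta$ is a unit, so the family is smooth and the $\eta_i$ are a basis. We treat the remaining points in three steps.

\smallskip
\emph{Step 1. The stable model $\mathcal Y$ after a base change $t=\tau^n$.}

At a simple zero of $j-1$ we have $\ord a=5$ and $\ord b=8$. Put $t=\tau^2$, $x=\tau^5x'$ and $y=\tau^3y'$. This gives a smooth family $\mathcal Y$ with central fibre $y'^5=x'^3+a_0x'$, where $a_0\ne0$. The Galois involution changes the signs of $x'$, $y'$ and $\tau$. The forms $t^{\gamma_i}\eta_i$ are a basis of the Hodge bundle of $\mathcal Y$.

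At a pole, write $s=s(e)$, so that $\ord a=2s$ and $\ord b=3s$. Put $t=\tau^{10}$, $x=t^sx'$ and $y=\tau^{6s}y'$. At $t=0$ the resulting cubic in $x'$ has one double root and one simple root. After a translation $u'=x'-x_0(t)$ the equation is
\[
y'^5=(u'^2-t^e\alpha(t))(u'-\beta(t)),
\]
with $\alpha,\beta$ units. Near the double root, multiplying $u'$ and $y'$ by units that depend only on $u'$ and $t$ turns it into
\[
v^5=u^2-\tau^{10e}.
\]

We use the usual stable reduction of this singularity (cf.~\cite{Ha00}). Blow up $v^5=u^2-\rho^{10}$ with weights $(5,2,1)$ for $(u,v,\rho)$, and then substitute $\rho=\tau^e$. The central fibre of the resulting family $\mathcal Y$ consists of two smooth genus $2$ curves meeting at one node:
\begin{itemize}
\item $C_0$, the smooth model of $y'^5=u'^2(u'-\beta(0))$;
\item $C_1\colon V^5=U^2-1$, where $U=u/\tau^{5e}$ and $V=v/\tau^{2e}$.
\end{itemize}
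At the node, $\mathcal Y$ has equation $zw=\tau^e$, where $z=u/v^2$, $C_0=\{w=0\}$ and $C_1=\{z=0\}$. Elsewhere $\mathcal Y$ is smooth over the disc.

The forms $\tau^{3e}du'/y'^4$ and $\tau^edu'/y'^3$ vanish on $C_0$. On $C_1$ they give, up to constants, the basis $dU/V^4$, $dU/V^3$ of regular differentials. The forms $u'du'/y'^4$ and $du'/y'^2$ vanish on $C_1$ and give a basis on $C_0$. Hence these four forms are a basis of the Hodge bundle. They are the $t^{\gamma_i}\eta_i$, once $\eta_3$ is replaced by $\eta_3-t^sx_0\eta_1$.

\smallskip
\emph{Step 2. Proof of} (i).

A meromorphic $2$-form on $S$ is holomorphic over a neighbourhood of $p$ if and only if its pull-back to a resolution of $\mathcal Y$ is holomorphic. The surface $\mathcal Y$ has at worst a rational double point, and $dt=n\tau^{n-1}d\tau$. By Step~1, the form $\sum h_i(t)\eta_i\wedge dt$ is therefore holomorphic exactly when
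\[
n(\ord_ph_i-\gamma_i)+n-1\ge0\quad\text{for all }i.
\]
Since $n\gamma_i\in\ZZ$, this means $\ord_ph_i\ge\lfloor\gamma_i\rfloor$.

\smallskip
\emph{Step 3. Computation of $\varepsilon$.}

We take the quotient of $\mathcal Y$ by the Galois group, resolve it, and contract the vertical $(-1)$-curves.

At a simple zero of $j-1$ the involution has two fixed points, the origin and the point at infinity. The fibre is a double curve of genus $2$ with two $(-2)$-curves attached. Its Euler number is $0$, so $\varepsilon=6$.

At a pole, a generator $\zeta$ of $\mu_{10}$ acts by
\[
\tau\mapsto\zeta\tau,\quad u'\mapsto u',\quad y'\mapsto\zeta^{-6s}y',\quad
z\mapsto\zeta^{2s}z,\quad (U,V)\mapsto((-1)^eU,\ \zeta^{-6s-2e}V).
\]
Elements acting trivially on a component are reflections along it. So away from the node we may apply Section~\ref{sub.cyclic}, with $N$ the order of the action on the component and $\tau_1=\tau^{10/N}$.

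On $C_0$ the action is trivial if $s=0$. Otherwise it has order $5$ and the quotient is rational. Besides the node, it fixes the point at infinity and the simple root, with local coordinates $u'/y'^2$ and $y'$. Their valencies are $1/5$ and $3/5$ for $s=1$, and $2/5$ and $1/5$ for $s=3$.

On $C_1$ the action is trivial for $e=2,6,10$, and in the other cases the quotient is rational. For $e=4$ it has order $5$, and both points with $V=0$ have valency $1/5$. For $e=1,3$ it has order $10$. Then the orbit $U=0$ has valency $1/2$, and the orbit $V=0$ has valency $2/5$ if $e=1$ and $1/5$ if $e=3$.

At the node the quotient is toric, with torus coordinates $t$ and $\xi=z\tau^{-2s}$. The ratio $\ord\xi/\ord t$ is $-s/5$ along $C_0$ and $(e-2s)/10$ along $C_1$. A resolution is given by a sequence of reduced fractions joining these two numbers, in which consecutive terms have determinant $\pm1$. The denominators are the multiplicities in the fibre.

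The resolved fibres are thus the following trees of smooth curves. A star marks a component of genus $2$, and all other components are rational.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|l|c|c|l}
e&\text{fractions}&\text{chain}&\text{arms on }C_0&\text{arms on }C_1&\text{contracted}\\ \hline
1&0,\frac1{10}&1^*,10&&(4,2),\,(5)&10,5,4,2\\
2&-\frac15,0&5,1^*&(1),\,(3,1)&&5,3\\
3&-\frac35,-\frac12,-\frac13,-\frac3{10}&5,2,3,10&(2,1),\,(1)&(2),\,(5)&5,10,5\\
4&0,\frac13,\frac25&1^*,3,5&&(1),\,(1)&5,3\\
6&-\frac35,-\frac12,0&5,2,1^*&(2,1),\,(1)&&5\\
10&0,1&1^*,1^*&&&
\end{array}
\]
The self-intersection of a component is minus the sum of the adjacent multiplicities, divided by its own multiplicity. This determines the successive $(-1)$-curves, whose multiplicities are listed in the last column. None remains after these contractions.

If the tree has $c$ components, of which $c^*$ are starred and $c'$ are contracted, then $\varepsilon=7+c-4c^*-c'$. This gives the stated values.
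\end{proof}

\begin{proposition}\label{prop.inv}
The invariants of $S$ are given by
\begin{align}
60\chi&=-47n_1-16n_2+63n_3+22n_4+72n_6+100n_{10}+15\nu+90r,\label{eq.chi}\\
20k&=27n_1+56n_2+137n_3+58n_4+88n_6+45\nu+30r.\label{eq.k}
\end{align}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop.local}(i), the rational section $\eta_1\wedge\dots\wedge\eta_4$ of $\det f_*\omega_{S/B}$ has order
\[
-\sum_i\lfloor\gamma_i\rfloor=-14\theta(p)-\tfrac25e(p)+\varphi(p)
\]
at $p$. Together with \eqref{eq.theta}, this gives $\deg f_*\omega_{S/B}=d/15+\sum_p\varphi(p)$. From \eqref{eq.fib} and \eqref{eq.genus} we obtain
\[
\chi=\sum_{\rm poles}\Bigl(\frac{19e}{60}+\varphi-\frac32\Bigr)+\frac\nu4+\frac{3r}2,
\qquad
c_2=\sum_{\rm poles}(e-6+\varepsilon)+3\nu+6r .
\]
Now insert the values from Proposition~\ref{prop.local}(ii). The first formula becomes \eqref{eq.chi}, and the second becomes
\[
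c_2=-n_1+2n_2+10n_3+4n_4+8n_6+5n_{10}+3\nu+6r .
\]
Formula \eqref{eq.k} follows from $k=c_2-3\chi$.
\end{proof}

\begin{remark}\label{rem.steps}
Three more poles of order $10$ raise $\chi$ by $5$ and leave $k$ unchanged. Raising $r$ by $2$ raises both $\chi$ and $k$ by $3$, and $g$ by $1$. So we need five residue classes of $\chi$ for each of three consecutive values of $k$.
\end{remark}

\section{Existence of good functions}\label{sec.exist}

\begin{proposition}\label{prop.exist}
For each row of Table~\ref{tab.types} and all integers $i,n\ge0$, there is a good function with the listed pole orders, the listed $\nu$, and $r$ replaced by $r+2n$.
\end{proposition}

\begin{table}[ht]
\[
\begin{array}{r|l|c|c||c|l|l}
\text{row}&\text{pole orders}&\nu&r&k&\chi&g\\ \hline
1&2^2,4,10&0&1&10&3&1\\
2&1^2,4^2,10^{2+3i}&0&1&10&4+5i&1+i\\
3&1^2,4,6,10^{3+3i}&0&0&10&5+5i&1+i\\
4&1^2,2,10^{2+3i}&0&3&10&6+5i&2+i\\
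5&1^2,2,10^{5+3i}&2&0&10&7+5i&1+i\\
6&2^2,4,10^{4+3i}&0&1&10&8+5i&2+i\\ \hline
7&1^6,4,10^5&0&0&11&4&0\\
8&1,2,3,10^{3+3i}&0&0&11&5+5i&1+i\\
9&1,4,10&1&3&11&6&2\\
10&1,4,10^{4+3i}&3&0&11&7+5i&1+i\\
11&1^4,2^2,10^{7+3i}&0&0&11&8+5i&1+i\\
12&1^6,4,10^{8+3i}&0&0&11&9+5i&1+i\\
13&1,4,10^{4+3i}&1&3&11&11+5i&3+i\\ \hline
14&3,4,10^{2+3i}&1&0&12&5+5i&1+i\\
15&1^5,10^{4+3i}&1&2&12&6+5i&1+i\\
16&1,2^3,10^{5+3i}&1&0&12&7+5i&1+i\\
17&1^3,2,4,10^{6+3i}&1&0&12&8+5i&1+i\\
18&10^{3+3i}&4&2&12&9+5i&2+i
\end{array}
\]
\caption{Ramification data. The last three columns are the values given by \eqref{eq.k}, \eqref{eq.chi} and \eqref{eq.genus}.}\label{tab.types}
\end{table}

Every row satisfies condition (iii) of Definition~\ref{def.good}, so only the existence of the branched cover has to be shown.

By a \emph{map} we mean a connected trivalent ribbon graph, possibly with free half-edges. Equivalently, it is a transitive pair of permutations $\sigma_0,\sigma_1$ of the half-edges, where all cycles of $\sigma_0$ have length $3$ and $\sigma_1^2=1$. The free half-edges are the fixed points of $\sigma_1$, and the faces are the cycles of $\sigma_0\sigma_1$. Each side of an edge, and each free half-edge, contributes $1$ to the length of its face.

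We start from five maps:
\begin{itemize}
\item $\Theta$, the planar theta graph, with pairwise adjacent faces $X,Y,Z$ of length $2$;
\item $\Theta'$, the theta graph on the torus, with one face $X$ of length $6$;
\item $\mathbf T$, the tetrahedron, with pairwise adjacent faces $W,X,Y,Z$ of length $3$;
\item $\Omega$, two loops joined by an edge, with a face $X$ of length $4$ on both sides of that edge, and faces $Y,Z$ of length $1$;
\item $\mathbf O$, one vertex with a loop and a free half-edge, with faces $X$ and $Y$ of lengths $1$ and $2$.
\end{itemize}

Take an edge with faces $X$ and $Y$ on its two sides. We allow $X=Y$, in which case the two increments below are added. There are three elementary operations.
\begin{itemize}
\item $\sH_{XY}$: subdivide the edge and attach a free half-edge pointing into $X$. The lengths of $X$ and $Y$ grow by $2$ and $1$.
\item $\sL_{XY}$: subdivide the edge and attach, inside $X$, a new edge ending in a loop. The lengths grow by $4$ and $1$, and a face of length $1$ appears. The new edge has $X$ on both sides.
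\item $\sD_{XY}$: double the middle third of the edge. Both lengths grow by $2$, and a face of length $2$ appears, adjacent to $X$ and $Y$. We write $\sD^M_{XY}$ to give this face the name $M$.
\end{itemize}

A fourth operation uses a map $\mathcal M_i$ without free half-edges and with face lengths $3,9,10^{3i}$, the first two faces being adjacent.
\begin{itemize}
\item $\sP^{(i)}_{XY}$: subdivide the given edge, and subdivide an edge of $\mathcal M_i$ between the faces of lengths $3$ and $9$. Join the two new vertices by an edge, so that $X$ merges with the face of length $3$. The lengths of $X$ and $Y$ grow by $7$ and $1$, and $3i+1$ faces of length $10$ appear.
\end{itemize}
All four operations preserve connectedness and the existing adjacencies between faces.

\begin{lemma}
The map $\mathcal M_i$ exists for every $i\ge0$.
\end{lemma}

\begin{proof}
Replacing one vertex of $\Theta'$ by a triangle gives $\mathcal M_0$. Given $\mathcal M_i$, apply $\sP^{(i)}_{YZ}$ and $\sP^{(0)}_{ZX}$ to $\Theta$. The faces $X,Y,Z$ acquire lengths $3,9,10$, and there are $3i+2$ further faces of length $10$. This is $\mathcal M_{i+1}$.
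\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.exist}]
Multiplication by a suitable transposition merges two given cycles of a permutation, or splits a given cycle into two of prescribed lengths. Call this a \emph{move}.

Suppose that a map has $\nu$ free half-edges, and that $r_0$ moves turn its face lengths into the required pole orders, where $r_0\le r$ and $r_0\equiv r\pmod2$. Adding pairs of equal transpositions, we get a relation
\[
\sigma_0\sigma_1\tau_1\cdots\tau_{r+2n}\,\sigma_\infty=1 .
\]
Here the $\tau_l$ are transpositions and $\sigma_\infty$ has the required cycle type. The group they generate together with $\sigma_0,\sigma_1$ is transitive, so Riemann's existence theorem provides $B$ and $j$.

Table~\ref{tab.maps} gives such a map and moves for each row. Each entry is checked by adding the increments above. In row~3, for example, the final lengths are
\[
X\colon 2+2+1+4+1=10,\qquad Y\colon 2+2=4,\qquad Z\colon 2+1+7=10,\qquad M\colon 2+4=6,
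\]
and there are also two faces of length $1$ and $3i+1$ further faces of length $10$.
\end{proof}

\begin{table}[ht]
\small
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{r|c|l|l}
\text{row}&\text{start}&\text{operations}&\text{moves}\\ \hline
1&\Theta'&2\sD_{XX}&14\to4,10\\
2&\Omega&\sL_{XX},\ \sP^{(i)}_{YX}&8\to4,4\\
3&\Theta&\sD^M_{XY},\ \sL_{MX},\ \sL_{XZ},\ \sP^{(i)}_{ZX}&\\
4&\Omega&\sP^{(i)}_{XX}&12\to2,10\\
5&\mathbf T&\sP^{(i)}_{WX},\ \sL_{YX},\ \sL_{ZX},\ \sD_{YZ},\ \sH_{XY},\ \sH_{XZ}&\\
6&\mathbf T&\sP^{(i)}_{XZ},\ \sP^{(0)}_{YW}&4\to2,2\\ \hline
7&\mathbf T&\sD^M_{XY},\ \sL_{MX},\ \sL_{MY},\ \sD^N_{XZ},\ 2\sL_{NX},\ \sL_{YZ},\ \sL_{ZW}&\\
8&\Theta&\sL_{YZ},\ \sD_{YY},\ \sP^{(i)}_{ZX}&\\
9&\Theta'&\sL_{XX},\ \sH_{XX}&14\to4,10\\
10&\mathbf T&\sP^{(i)}_{WX},\ \sL_{YZ},\ 3\sH_{ZY}&\\
11&\mathbf T&\sD^M_{XY},\ \sL_{MX},\ \sL_{MY},\ \sD^N_{ZW},\ \sL_{ZN},\ \sP^{(i)}_{NZ},\ \sL_{XW},\ 2\sD_{YW}&\\
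12&\mathbf T&\sP^{(i)}_{WZ},\ \sD^N_{XY},\ \sD^Q_{NY},\ \sD^M_{NQ},\ \sD^R_{XY},\ 2\sL_{MQ},\ 2\sL_{RX},\ \sL_{NX},\ \sL_{QY}&\\
13&\Theta&\sH_{ZX},\ \sP^{(i)}_{XY},\ \sP^{(0)}_{YZ}&5\to1,4\\ \hline
14&\Theta&\sH_{YZ},\ \sP^{(i)}_{ZX}&\\
15&\Omega&3\sL_{XX},\ \sH_{XX},\ \sP^{(i)}_{XX}&30\to10,20\to10^3\\
16&\mathbf T&\sP^{(i)}_{WX},\ \sL_{XY},\ \sH_{XZ},\ 3\sD_{YZ}&\\
17&\mathbf T&\sD^M_{XY},\ \sL_{MX},\ \sL_{MY},\ \sD^N_{XZ},\ \sH_{ZN},\ \sP^{(i)}_{NZ},\ \sL_{YW},\ \sD_{XZ}&\\
18&\mathbf O&3\sH_{XY},\ \sP^{(i)}_{XY}&6,14\to20\to10^2
\end{array}
\]
\caption{The maps. Operations are applied from left to right, and a coefficient indicates repetition.}\label{tab.maps}
\end{table}

\section{Proof of the Main Theorem}\label{sec.proof}

\subsection{The range $8\chi-7\le K^2\le9\chi-10$}

If $g\ge1$, every rational curve on $S$ is vertical, so $S$ is minimal. We need just one surface with $g=0$.

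\begin{lemma}\label{lem.minimal}
The surface given by row~$7$ of Table~\ref{tab.types}, with $n=0$, is minimal.
\end{lemma}

\begin{proof}
Choose a coordinate $t$ on $B=\PP^1$ such that $\infty$ is not a pole of $j$. All the $\theta(p)$ are integers, so after rescaling $\theta=0$ at every finite point. Since $d=60$, equation \eqref{eq.theta} gives $\theta(\infty)=-2$. Thus $a$ and $b$ are polynomials without common zeros, with $\deg a\le20$, $\deg b\le30$ and $\deg\Delta=60$. The zeros of $\Delta$ have orders $1^6,4,10^5$.

By Proposition~\ref{prop.local}(i), the form $\eta_4\wedge dt$ is holomorphic on $S$. A $(-1)$-curve $\Gamma$ would be horizontal and contained in its zero divisor. On a general fibre $\eta_4$ vanishes only where $y=0$. Hence $\Gamma$ is a component of the trisection $x^3+ax+b=0$.

The monodromy of this trisection is a transposition at each of the six simple zeros of $\Delta$, and is trivial elsewhere. A component of degree $2$ or $3$ therefore has genus $2$ or $1$. So $\Gamma$ is a section $x=x_1(t)$, $y=0$, where $x_1$ is a polynomial of degree at most $10$. Then
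\[
\Delta=h^2\,(3x_1^2+4a),\qquad h=3x_1^2+a .
\]
The polynomials $h$ and $3x_1^2+4a$ must both have degree $20$. They are coprime, since a common zero would be a zero of $a$ and $b$. Hence the zeros of $h$ have order $5$, except for at most one of order $2$. It follows that $h$ has exactly four zeros, all of order $5$.

Consider $\eta_1=5\,dy/(3x^2+a)$ as a rational section of $\omega_{S/B}|_\Gamma$.
\begin{itemize}
\item At a finite point with $h\ne0$, the model \eqref{eq.curve} is smooth over $B$ along $\Gamma$ and agrees there with $S$. So $\eta_1$ is a generator.
\item At a zero of $h$ we have $e=10$, and $\Gamma$ meets $C_1$ at a point with $V=0$. There $t^3\eta_1$ is a generator, so $\eta_1$ has a pole of order $3$.
\item At infinity the fibre is smooth and $\gamma_1=-14$, so $\eta_1$ vanishes to order $14$.
\end{itemize}
Therefore $K_{S/B}\cdot\Gamma=14-12=2$, and $K_S\cdot\Gamma=0$. This is a contradiction.
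\end{proof}

\begin{proposition}\label{prop.high}
Every admissible pair with $8\chi-7\le K^2\le9\chi-10$ is realized by a minimal surface of general type with a genus $4$ fibration.
\end{proposition}

\begin{proof}
The inequalities say that $k\ge10$ and $\chi\ge k-7$. Write $k=k_0+3n$ with $k_0\in\{10,11,12\}$ and $n\ge0$, and put $\chi_0=\chi-3n$. Then $\chi_0\ge k_0-7$, and every such pair $(k_0,\chi_0)$ appears in Table~\ref{tab.types}.

Propositions~\ref{prop.exist} and~\ref{prop.inv} give a surface $S$ with invariants $k$ and $\chi$. Either $g\ge1$ or Lemma~\ref{lem.minimal} applies, so $S$ is minimal. Since $\chi\ge3$ and $K_S^2>0$, it is of general type.
\end{proof}

\subsection{The range $8\chi-19\le K^2\le8\chi-8$}

Here we use the classical device behind Burniat's surfaces, see \cite{Cat99}. A point lying on all three branch divisors of a bidouble cover gives a singularity $\frac14(1,1)$. Resolving it lowers $K^2$ by one and does not change $\chi$.

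\begin{proposition}\label{prop.strip}
Every admissible pair with $8\chi-19\le K^2\le8\chi-8$ is realized by a minimal surface of general type.
\end{proposition}

\begin{proof}
Let $F$ and $G$ be the classes of the vertical and horizontal lines of $\PP^1\times\PP^1$. We choose three smooth curves $D_1,D_2,D_3$ that meet pairwise transversally and have exactly $l$ points in common.

\smallskip
\emph{Case 1: $K^2=8\chi-8-l$ with $0\le l\le7$.} Here $\chi\ge2$. Let $D_2\in|2F+2G|$ be an elliptic curve embedded by two line bundles of degree $2$ whose difference is not torsion. Starting from a general point and applying the two covering involutions alternately, we get distinct points $p_0,\dots,p_9$. We arrange that $p_{2i-1},p_{2i}$ lie on a horizontal line and $p_{2i},p_{2i+1}$ lie on a vertical line.

Let $D_3\in|4G|$ consist of the horizontal lines through $p_1,\dots,p_8$. These eight points lie on five vertical lines, which contain $1,2,2,2,1$ of them. Choose at most four of these lines containing exactly $l$ of the points, and add general vertical lines to obtain $D_1\in|2\chi F|$.

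\smallskip
\emph{Case 2: $K^2=8\chi-16-l$ with $0\le l\le3$.} Here $\chi\ge3$. Let $D_3\in|2F+4G|$ be smooth, and let $D_2$ consist of two general horizontal lines. The four points of $D_2\cap D_3$ lie on distinct vertical lines transversal to $D_3$. Take $l$ of these lines, and add general vertical lines to obtain $D_1\in|(2\chi-2)F|$.

\smallskip
In both cases let $Y$ be the blow-up of the $l$ triple points, $E$ the sum of the exceptional curves, and $\widetilde D_i$ the strict transforms. They define a smooth bidouble cover $S\to Y$ with
\[
L_1=F+3G-E,\qquad L_2=\chi F+2G-E,\qquad L_3=(\chi\pm1)F+G-E,
\]
where the plus sign belongs to Case~1. By Riemann--Roch,
\[
\chi(\oo_Y(-mF-m'G+E))=(m-1)(m'-1).
\]
So \eqref{eq.bidouble} gives $\chi(\oo_S)=\chi$. Moreover,
\[
A:=2K_Y+\textstyle\sum_i\widetilde D_i\sim\widetilde D_2+(2\chi-4)F ,
\]
and $K_S^2=A^2$ is the prescribed positive number.

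The divisor $A$ can be negative only on a component of $\widetilde D_2$. In Case~1 we have $A\cdot\widetilde D_2=4\chi-l>0$. In Case~2 the degree of $A$ on either component is at least $2\chi-6\ge0$. Hence $A$ is nef and big, and $S$ is minimal of general type.
\end{proof}

The Main Theorem follows from Theorem~\ref{thm.persson}, Proposition~\ref{prop.strip} and Proposition~\ref{prop.high}. \qed

\begin{remark}
The surfaces of Section~\ref{sec.main} cannot fill all nine remaining lines. Indeed, \eqref{eq.k} has no solution in nonnegative integers when $k=1,2,4$ or $5$.
\end{remark}

\begin{thebibliography}{BHPV}

\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[BC08]{BC08} I. Bauer, F. Catanese, \emph{A volume maximizing canonical surface in $3$-space}, Comment. Math. Helv. 83 (2008), 387--406.

\bibitem[BSS26]{BSS26} R. \.I. Baykur, A. I. Stipsicz, Z. Szab\'o, \emph{Small Lefschetz fibrations on the BMY line}, arXiv:2610.02261.

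\bibitem[CS10]{CS10} D. Cartwright, T. Steger, \emph{Enumeration of the $50$ fake projective planes}, C. R. Math. Acad. Sci. Paris 348 (2010), 11--13.

\bibitem[Cat99]{Cat99} F. Catanese, \emph{Singular bidouble covers and the construction of interesting algebraic surfaces}, Contemp. Math. 241 (1999), 97--120.

\bibitem[Ch87]{Ch87} Z. Chen, \emph{On the geography of surfaces. Simply connected minimal surfaces with positive index}, Math. Ann. 277 (1987), 141--164.

\bibitem[Ch91]{Ch91} Z. Chen, \emph{The existence of algebraic surfaces with preassigned Chern numbers}, Math. Z. 206 (1991), 241--254.

\bibitem[Ha00]{Ha00} B. Hassett, \emph{Local stable reduction of plane curve singularities}, J. Reine Angew. Math. 520 (2000), 169--194.

\bibitem[Hi83]{Hi83} F. Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, in: Arithmetic and Geometry II, Progr. Math. 36, Birkh\"auser, 1983, 113--140.

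\bibitem[Is83]{Is83} M.-N. Ishida, \emph{The irregularities of Hirzebruch's examples of surfaces of general type with $c_1^2=3c_2$}, Math. Ann. 262 (1983), 407--420.

\bibitem[Pa91]{Pa91} R. Pardini, \emph{Abelian covers of algebraic varieties}, J. Reine Angew. Math. 417 (1991), 191--213.

\bibitem[Pe81]{Pe81} U. Persson, \emph{Chern invariants of surfaces of general type}, Compositio Math. 43 (1981), 3--58.

\bibitem[RU15]{RU15} X. Roulleau, G. Urz\'ua, \emph{Chern slopes of simply connected complex surfaces of general type are dense in $[2,3]$}, Ann. of Math. 182 (2015), 287--306.

\bibitem[So84]{So84} A. J. Sommese, \emph{On the density of ratios of Chern numbers of algebraic surfaces}, Math. Ann. 268 (1984), 207--221.

\end{thebibliography}

\end{document}
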